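\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\FJ}{\operatorname{FJ}}
\newcommand{\ev}{\operatorname{ev}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\begin{document}

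\title{Algebraic cycles for newforms with CM by $\Q(\sqrt{-3})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We link the newforms with CM by $\Q(\sqrt{-3})$, of every weight and level, to powers of the Fermat cubic curve by algebraic correspondences, as predicted by the conjectures of Hodge and Tate. It follows that the modularity of the singular K3 surface of discriminant $3$, and of all its twists, is induced by cycles over $\Q$. We also deduce the Tate conjecture for all products of Kuga--Sato varieties of $3$-power level.
\end{abstract}

\section{Introduction}

Sch\"utt \cite{S} showed that the twists of one singular K3 surface account for all newforms of weight $3$ with rational coefficients and CM by $\Q(\sqrt{-3})$. This is an identity of $L$-series. The Tate conjecture asks for a geometric reason, namely an algebraic correspondence between each twist and an elliptic modular surface. We prove that these correspondences exist. In fact, we treat all newforms with CM by $\Q(\sqrt{-3})$, without any restriction on the weight, the level or the coefficients: their motives are isomorphic to pieces of powers of the Fermat cubic $E$ by means of algebraic cycles. The conjecture and the results are stated in Section \ref{s:conj}.

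The proof starts from an explicit holomorphic form on a triple cover of the configuration space of points on a line. The Euclidean algorithm shows that it comes from a power of $E$ (Sections \ref{s:E} and \ref{s:line}). A product of three such forms lives on a fibre power of the family of cyclic trigonal curves of genus $4$. It descends to a Kuga variety over a Picard modular threefold of level $3$ (Sections \ref{s:trig} and \ref{s:picard}). This gives one class in each weight.

The last two sections produce all levels. We restrict Hecke translates of these classes to a modular curve, and we use theta functions to see that every twist occurs. The construction depends on the cube roots of unity, and we prove nothing about other imaginary quadratic fields.

\section{The conjecture for CM-forms}\label{s:conj}

Let $N\geq 3$ and $k\geq 0$. We write $\cE^k$ for the $k$-fold fibre product of the universal elliptic curve over the modular curve $Y(N)$. The Kuga--Sato variety $W_k(N)$ is Deligne's smooth compactification of $\cE^k$ \cite{De}. Its holomorphic $(k+1)$-forms are the forms
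\[
f(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_k,\qquad f\in S_{k+2}(\Gamma(N)).
\]
We say that a cusp form has CM by a field $K$ if it is a linear combination of $\mathrm{GL}_2^+(\Q)$-translates of newforms with CM by $K$. The Galois representation $V_f$ of such a newform is induced from a Hecke character of $K$. Over a suitable number field, it therefore also occurs in the cohomology of $E^{k+1}$, where $E$ is an elliptic curve with CM by $K$. Let $\omega\neq0$ be a holomorphic $1$-form on $E$ and put
\[
e_n=\omega\boxtimes\dots\boxtimes\omega\in H^{n,0}(E^n).
\]
Then the Tate conjecture has the following special case.

\begin{Conjecture}[cf.~{\cite[Ch.~V]{Sp}, \cite[\S2.4]{BDP}}]\label{Conj}
Every cusp form in $S_{k+2}(\Gamma(N))$ with CM by $K$ is a linear combination of forms $\Gamma_*e_{k+1}$, where the $\Gamma$ are algebraic cycles of codimension $k+1$ on $E^{k+1}\times W_k(N)$ over $\overline\Q$.
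\end{Conjecture}

For $k=0$ this is a statement about divisors, due to Shimura \cite{Sh}. For $k>0$, the published cases that we know of are isolated. They come from elliptic modular surfaces which are K3 \cite{SI}, or from explicit geometry in small level, such as Schoen's work on the newform of weight $4$ and level $9$ \cite{Sn}. Each of them extends to the twists by Dirichlet characters, but not to other twists of the Hecke character, such as the cubic twists in \cite[\S8]{S}. The conjecture is the hypothesis behind the Chow--Heegner points of \cite{BDP}, and it is an instance of \cite[Question 7.4]{HKS}. It does not follow from the recently announced Hodge conjecture for CM abelian varieties \cite{OA}, because the problem is precisely to connect $W_k(N)$ with an abelian variety.

From now on, let $\zeta=e^{2\pi i/3}$, $K=\Q(\zeta)$ and $\OO=\Z[\zeta]$. We take for $E$ the Fermat cubic, with $\zeta^*\omega=\zeta\omega$.

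\begin{Theorem}\label{Thm}
Conjecture \ref{Conj} holds for $K=\Q(\sqrt{-3})$, for all $k\geq0$ and all $N\geq3$.
\end{Theorem}

The proof will occupy Sections \ref{s:E}--\ref{s:twist}. Let $\Psi_n\subset H^n(E^n,\Q)$ be the Hodge structure of rank two spanned over $\C$ by $e_n$ and $\bar e_n$. By the theorem, the part of $H^{k+1}(W_k(N),\Q)$ with CM by $K$ is a sum of images of $\Psi_{k+1}$ under algebraic correspondences. The conjectures of Hodge and Tate are known for powers of $E$. Hence all Hodge and Tate classes in tensor products of these parts and of $H^*(E)$ are algebraic. We note two further consequences.

\begin{Corollary}\label{Cor:K3}
Let $X$ be a singular K3 surface over $\Q$ whose discriminant is $3$ times a square, for instance one of the twists in \cite[\S8]{S}. Let $f$ be its newform \cite{Li}, $N$ the level and $W$ the elliptic modular surface of $\Gamma_1(N)$. Then a cycle on $X\times W$, defined over $\Q$, maps the transcendental part $T_X\otimes\Q$ isomorphically onto the $f$-part $M(f)$ of $H^2(W,\Q)$.
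\end{Corollary}

\emph{Proof:} By \cite{SI}, there is an algebraic isomorphism $T_X\otimes\Q\to\Psi_2$ over $\overline\Q$. Theorem \ref{Thm}, followed by the push-forward to $W$ and a Hecke projector, gives an algebraic isomorphism $\Psi_2\to M(f)$. Inserting endomorphisms of $E$, we see that the algebraic maps $T_X\otimes\Q\to M(f)$ form a $\Q$-vector space $H$ of dimension two. The absolute Galois group of $\Q$ acts on $H$ through a finite quotient. For dimension reasons, $H\otimes\Q_\ell$ consists of all $\ell$-adic maps which commute with an open subgroup. By modularity, it contains a non-zero invariant. Hence so does $H$, and we average a corresponding cycle over its conjugates. \qed

\begin{Corollary}\label{Cor:Tate}
Let $Z$ be a product of copies of $E$ and of Kuga--Sato varieties $W_{k_i}(3^{n_i})$. Then every class in $H^{2r}(Z_{\overline\Q},\Q_\ell(r))$ which is fixed by an open subgroup of the Galois group is algebraic.
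\end{Corollary}

\emph{Proof:} The cohomology of $W_k(N)$ is spanned by algebraic classes and by images of the parabolic cohomology of $W_j(N)$, $j\leq k$, under algebraic correspondences (cf.~\cite{Go}). Indeed, the boundary is a union of tori, so it only contributes algebraic classes (see the proof of Lemma \ref{Lem:Euclid}), and the rest is given by the Leray spectral sequence of $\cE^k\to Y(N)$. Tensor products of the $V_g$ and of $H^1(E)$ are semisimple on every open subgroup. So it suffices to treat the Tate classes in such tensor products.

If $g$ has no CM, the Lie algebra of the Galois image on $V_g$ contains $\mathfrak{sl}_2$ over $\overline\Q_\ell$ \cite{Ri}. If the adjoint representations of two such forms agree on an open subgroup, then they agree, and the forms are twists of each other. By Goursat's lemma, the derived Lie algebra on our tensor product has one factor $\mathfrak{sl}_2$ for each twist class without CM. Its invariants are generated by the pairings between twists and by the CM-factors. The pairings are algebraic, being induced by Hecke and twisting correspondences. This leaves the Tate classes in the product of the CM-factors. At $3$-power level, only CM by $K$ can occur, so Theorem \ref{Thm} applies. \qed

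\section[Forms coming from E]{Forms coming from $\boldsymbol{E}$}\label{s:E}

Let $F\subset\C$ be the maximal abelian extension of $\Q$ and $G_F=\Gal(\overline\Q/F)$. We fix an isomorphism $\C\cong\overline\Q_\ell$. Then $G_F$ acts $\C$-linearly on the complex cohomology of any variety over $F$, and it acts trivially on Tate twists. It acts on $\omega$ by a character $\psi$ of infinite order.

Let $U$ be the group of elements of norm one in $\widehat\OO^\times$, and let $U(3)$ be the subgroup of those congruent to $1$ mod $3$. Then $U=\mu_6\times U(3)$. Since $E[3]$ is rational over $K$, the action on the torsion of $E$ is given by a character
\[
\rho:G_F\to U(3).
\]
By the theory of complex multiplication, $\rho$ identifies $\Gal(K^{\rm ab}/F)$ with $U(3)$.

Let $Z$ be a smooth quasi-projective variety over $F$, not necessarily connected, with smooth projective compactification $\overline Z$. We define
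\[
A^n(Z)\subset H^0(\overline Z_\C,\Omega^n)
\]
as the $\C$-span of the forms $\Gamma_*e_n$, where $\Gamma$ is a cycle of codimension $n$ on $E^n\times\overline Z$ over $\overline\Q$. This space is a birational invariant. It carries the twisted Galois action
\[
\sigma*\alpha=\psi(\sigma)^{-n}\sigma(\alpha),\qquad\text{so that}\quad\sigma*(\Gamma_*e_n)=(\sigma\Gamma)_*e_n.
\]
We call $\alpha$ \emph{invariant} if it is fixed by this action. Composition of correspondences shows that the spaces $A^n$ are stable under wedge products, under pull-back by arbitrary morphisms and under traces for generically finite maps. These operations are compatible with the twisted action.

\begin{Lemma}\label{Lem:A}
If an algebraic correspondence maps a class in $H^{n+r,r}(E^m)$ to $H^{n,0}(\overline Z)$, then the image lies in $A^n(Z)$.
\end{Lemma}

\emph{Proof:} Up to permutation, a K\"unneth monomial of type $(n+r,r)$ is the product of $e_n$ with classes $1$, $\omega\wedge\bar\omega$ and $\omega\boxtimes\bar\omega$. These are linear combinations of algebraic classes. \qed

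\section{Points on a line}\label{s:line}

For distinct $z_1,\dots,z_n\in\A^1$, put
\[
P(t)=\prod_i(t-z_i),\qquad\Delta(z)=\prod_{i<j}(z_i-z_j).
\]
Let $M_n$ be the triple cover of the configuration space given by $D^3=\Delta(z)$. For $n=3q$ or $n=3q+1$, we define a $q$-form on $M_n$ by
\begin{equation}\label{eq:Omega}
\Omega_n=D\sum_{|I|=q}\Delta(z_I)^3\bigwedge_{i\in I}\frac{dz_i}{P'(z_i)}.
\end{equation}
In particular, $\Omega_0=\Omega_1=D$ is locally constant. If we give $z_i$ the \emph{charge} $\gamma_i=-2$ for $i\in I$ and $\gamma_i=1$ otherwise, then the term of $I$ reads
\begin{equation}\label{eq:charge}
\pm\prod_{i<j}(z_i-z_j)^{\gamma_i\gamma_j/3}\;dz_I.
\end{equation}
This formula is modelled on the screening operators of Dotsenko and Fateev \cite{DF}.

\begin{Proposition}\label{Prop:Omega}
$\Omega_n$ is an invariant element of $A^q(M_n)$.
\end{Proposition}

For $n=3q+1$, the cover extends to an \'etale cover of the configuration space of $\PP^1$. The group $\mathrm{SL}_2$ acts on it and preserves each term (\ref{eq:charge}), since the exponents involving $z_i$ add up to $-2$ for $i\in I$ and to $0$ otherwise. The restriction of $\Omega_{3q+1}$ to $z_n=\infty$ is $\pm\Omega_{3q}$. Hence we can assume $n=3q+1$ with $q\geq1$ for the rest of this section. We need two lemmas.

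\begin{Lemma}\label{Lem:hol}
$\Omega_n$ extends holomorphically to a smooth compactification $\overline M_n$.
\end{Lemma}

\emph{Proof:} Compactify the configuration space of $\PP^1$ as in \cite{FM}. The boundary has normal crossings, so the normalization in $M_n$ has quotient singularities. By \cite[Lem.~1.11]{St}, it suffices to check regularity in codimension one.

A boundary divisor corresponds to the collision of a set $J$ of $j\geq2$ points. Using $\mathrm{SL}_2$, we can assume that all points are finite. Write $z_i=x+\varepsilon b_i$ for $i\in J$, where two of the $b_i$ are fixed at $0$ and $1$. The divisor is $\varepsilon=0$, and $D$ is $\varepsilon^{j(j-1)/6}$ times a unit. Let $P_J=\prod_{i\in J}(t-z_i)$ and
\[
m_a=\sum_{i\in J}\frac{(z_i-x)^a\,dz_i}{P_J'(z_i)}
=\varepsilon^{a+1-j}\sum_{i\in J}\frac{b_i^a\,(dx+b_i\,d\varepsilon+\varepsilon\,db_i)}{\prod_{l\neq i}(b_i-b_l)}.
\]
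The sum $\sum_i b_i^a/\prod_{l\neq i}(b_i-b_l)$ vanishes for $a\leq j-2$ and equals $1$ for $a=j-1$. Hence the following forms are regular:
\[
m_a\;\;(a\geq j-1),\qquad m_{j-2}-d\varepsilon/\varepsilon,\qquad\varepsilon^{j-2-a}m_a\;\;(a\leq j-3).
\]
In (\ref{eq:Omega}), collect the terms with a given set $I\setminus J$, and put $s=|I\cap J|$. The points of $I\cap J$ enter through the forms $dz_i/P_J'(z_i)$ and through a function
\[
\Delta(t_1,\dots,t_s)^3\,g(t_1)\cdots g(t_s),
\]
where $g$ is holomorphic near $x$. We expand this function in powers of the $t_i-x$. This writes $\Omega_n/D$ as a convergent sum of regular forms times products $m_{a_1}\wedge\dots\wedge m_{a_s}$ with $a_1<\dots<a_s$. For every $r\leq s$, the function is divisible by $\Delta(t_1,\dots,t_r)^3$. Therefore
\begin{equation}\label{eq:a}
a_1+\dots+a_r\geq\tfrac32r(r-1),\quad\text{and equality implies }a_r\leq3r-3.
\end{equation}
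Take for $r$ the number of indices $a_i\leq j-2$. As a logarithmic form, the corresponding term of $\Omega_n$ has order in $\varepsilon$ at least
\[
\frac{j(j-1)}6+\sum_{i\leq r}(a_i+2-j)\;\geq\;\frac{(j-3r)(j-3r-1)}6\;\geq\;0.
\]
If the left-hand side is positive, the term is regular on the cover. If it is zero, then $j\geq3r$ and equality holds in (\ref{eq:a}). So $m_{j-2}$ does not occur, and again there is no pole. \qed

Let $R$ be the smooth variety of triples $(P,Q,s)$. Here $P$ is a monic polynomial of degree $n$, possibly with multiple roots, $Q$ has degree $n-1$ and leading coefficient $Q_0$, and
\[
s^3=Q_0^2\,\Res(P,Q)\neq0.
\]
We shall compare the partial fraction and the continued fraction of $Q/P$. The same comparison underlies the tridiagonal matrix models of \cite{DE}, and it is close to Anderson's evaluation of Selberg sums \cite{An}.

\begin{Lemma}\label{Lem:Euclid}
For every $i$, the lowest weight part $W_iH^i(R)$ is spanned by algebraic cycles defined over $K$.
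\end{Lemma}

\emph{Proof:} Apply the Euclidean algorithm to $(P,Q)$ and stratify by the degrees of the successive quotients $C_1,\dots,C_m$. These are arbitrary polynomials of the given degrees. They determine $(P,Q)$, because $P$ is monic. So each stratum of pairs is isomorphic to $\Gm^m\times\A^n$. This description holds over $\Z$, where $Q_0^2\Res(P,Q)$ is a unit, hence a monomial up to sign. Thus $R$ has a filtration by closed subsets whose successive differences are isomorphic over $K$ to varieties $\Gm^m\times\A^n$.

The lowest weight part of Borel--Moore homology is right exact for the decomposition into a closed subset and its complement \cite[\S7]{Ja}. For $\Gm^m\times\A^n$, it is spanned by the fundamental class. Hence the closures of the strata span it for $R$. \qed

\emph{Proof of Proposition \ref{Prop:Omega}:} Let $\Phi\subset\PP^n$ be the Fermat cubic $y_0^3+\dots+y_n^3=0$ of dimension $3q$. The group $\mu_3^{n+1}$ acts on it. The eigenspace of the character
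\[
\chi_\Phi(\xi)=\xi_0^2\,\xi_1\cdots\xi_n
\]
in $H^{3q}(\Phi)$ is a line $\C\varphi$ of Hodge type $(2q,q)$. It is spanned by the residue of $y_0/(\sum y_i^3)^{q+1}$ times the standard form on $\PP^n$. In particular, $S_n$ acts on it by the sign.

The cubic $\Phi$ contains the join of $q$ plane Fermat cubics and the three points $y_0^3+y_n^3=0$. By the inductive structure of Fermat varieties (\cite{SK}, \cite[Thm.~II]{Sd}), the join correspondence is injective on the tensor product of the primitive cohomology groups. Hence $\varphi$ is the image of $e_q$ under a linear combination of cycles over $K$.

Let $\Phi^\circ\subset\Phi$ be the complement of the coordinate hyperplanes, and let $\widehat\Phi\cong\Phi^\circ\times\Gm$ be the cone over it. Define $M_n\times\widehat\Phi\to R$ by
\[
P=\prod_{i=1}^n(t-z_i),\qquad\frac QP=\sum_{i=1}^n\frac{y_i^3}{t-z_i},\qquad s=(-1)^{n(n-1)/2}D^2\,y_0^2\,y_1\cdots y_n.
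\]
This is an \'etale Galois cover of the open subset $R^\circ$ where $P$ is square-free. Its group is generated by $S_n$, acting on $D$ by the sign, and by the maps $(D,y)\mapsto(\eta D,\xi y)$ with $\eta\in\mu_3$ and $\chi_\Phi(\xi)=\eta$. By Lemma \ref{Lem:hol}, we can form the class
\[
\Omega_n\boxtimes\bar\varphi\in H^{4q}(\overline M_n\times\Phi).
\]
Its pull-back to $M_n\times\widehat\Phi$ is fixed by the covering group. So it descends to $W_{4q}H^{4q}(R^\circ)$, which is a quotient of $W_{4q}H^{4q}(R)$. By Lemma \ref{Lem:Euclid}, there is a linear combination $\Gamma$ of cycles of codimension $2q$ on $\overline M_n\times\Phi$, defined over $K$, such that $[\Gamma]-\Omega_n\boxtimes\bar\varphi$ vanishes on $M_n\times\Phi^\circ$. By the K\"unneth formula,
\[
[\Gamma]-\Omega_n\boxtimes\bar\varphi\in I_1\otimes H^*(\Phi)+H^*(\overline M_n)\otimes I_2,
\]
where $I_1$ and $I_2$ consist of the classes supported on the respective boundaries.

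Each coordinate hyperplane is fixed pointwise by a factor $\mu_3$ on which $\chi_\Phi$ is non-trivial. Hence $\varphi$ is orthogonal to $I_2$. We deduce that $\Gamma_*\varphi-c\,\Omega_n\in I_1$, where $c=\pm\int_\Phi\varphi\wedge\bar\varphi\neq0$. This difference has type $(q,0)$, while $I_1$ contains no non-zero holomorphic form. Thus $\Gamma_*\varphi=c\,\Omega_n$. \qed

\section{The trigonal curves}\label{s:trig}

Consider the family of curves of genus $4$
\begin{equation}\label{eq:C}
C:\quad y^3=(x-a_1)\cdots(x-a_5),\qquad a_3=0,\quad a_5=1.
\end{equation}
The sixth branch point is $a_6=\infty$, and $a_1,a_2,a_4$ are coordinates on the moduli space $\mathcal M_{0,6}$. We let $\zeta$ act by $y\mapsto\zeta y$. Let $B\to\mathcal M_{0,6}$ be a finite \'etale cover over $F$ on which the differences $a_i-a_j$, $i<j\leq5$, have cube roots. It will be specified in the next section. Let $\cC^k$ be the $k$-fold fibre product of the curve over $B$, with coordinates $(x_r,y_r)$ on the factors.

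We give each branch point $a_i$ a colour $c(i)\in\{1,2,3\}$. Put $c(1)=c(2)=1$ and $c(3)=2$. The other colours depend on $k$. They are listed below, together with the number $d_c$ of points of colour $c$.
\begin{center}
\begin{tabular}{|c||c|c|}
\hline
$k\bmod 3$ & $c(4),c(5),c(6)$ & $d_1,d_2,d_3$\\
\hline
$0$ & $1,1,3$ & $4,1,1$\\
$1$ & $1,2,2$ & $3,3,0$\\
$2$ & $2,3,3$ & $2,2,2$\\
\hline
\end{tabular}
\end{center}
In each case, $k+d_c=3q_c+1$ with integers $q_c\geq0$, and $q_1+q_2+q_3=k+1$. Let $Z_c$ be the list consisting of $x_1,\dots,x_k$ and the finite branch points of colour $c$. It has $3q_c$ or $3q_c+1$ entries. We define the $(k+1)$-form
\[
\alpha_k=\Omega(Z_1)\wedge\Omega(Z_2)\wedge\Omega(Z_3).
\]
The product of the three cube roots involved is, up to a root of unity,
\begin{equation}\label{eq:roots}
\Delta(x)\;y_1\cdots y_k\prod_{\substack{i<j\leq5\\c(i)=c(j)}}(a_i-a_j)^{1/3}.
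\end{equation}
Hence $\alpha_k$ is a rational form on $\cC^k$. On a finite cover, it is a product of pull-backs of the forms of Proposition \ref{Prop:Omega}. Taking the trace, we obtain:

\begin{Lemma}\label{Lem:alpha}
$\alpha_k$ is an invariant element of $A^{k+1}(\cC^k)$. In particular, it is holomorphic. The action of $\zeta$ on any one factor multiplies it by $\zeta$.
\end{Lemma}

We shall now see that $\alpha_k\neq0$. Suppose that a closed holomorphic $(k+1)$-form on a smooth proper family vanishes on the fibres. Then integration over a flat family of $k$-cycles gives a closed holomorphic $1$-form on the base, which only depends on the homology class. We call it a \emph{period}.

Put $a_1=\varepsilon b$ and $a_2=\varepsilon$, where $b$ and $a_4$ stay in small discs away from $0$ and $1$, and $\varepsilon$ is small. The cover (\ref{eq:C}) splits over the annulus $|\varepsilon|\ll|x|\ll1$. Let $\delta$ be a circle around the origin on one of the three sheets. We write $\alpha_{k,\delta}$ for the period of $\alpha_k$ over $\delta\times\dots\times\delta$.

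\begin{Proposition}\label{Prop:period}
Continuation around $\varepsilon=0$ multiplies $\alpha_{k,\delta}$ by $e^{2\pi i/3}$. The coefficient of $db$ in $\alpha_{k,\delta}$ is $\varepsilon^{1/3}(g(b,a_4)+O(\varepsilon))$ with $g\neq0$.
\end{Proposition}

\emph{Proof:} The first claim is read off from (\ref{eq:roots}), where only $(a_1-a_2)^{1/3}$ has monodromy. For the second, we need the terms of $\alpha_k$ with differential $dx_1\wedge\dots\wedge dx_k\wedge da_1$. In such a term, each $dx_r$ comes from one factor $\Omega(Z_{c_r})$.

We combine the charges of the three factors into vectors in $\Z^3$, with standard basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$. Then $a_1$ has charge $-2\mathbf e_1$, each other $a_i$ has charge $\mathbf e_{c(i)}$, and $x_r$ has charge
\[
\gamma_r=(1,1,1)-3\mathbf e_{c_r},\qquad|\gamma_r|^2=6.
\]
By (\ref{eq:charge}), the coefficient of the term is, up to sign, the product of the differences of all finite points, each raised to a third of the scalar product of the charges. A sequence $(c_r)$ occurs if and only if the total charge, including $a_6$, is $(1,1,1)$.

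The points $a_1,a_2,a_3$ contribute $(a_1-a_2)^{-2/3}da_1=\varepsilon^{1/3}(b-1)^{-2/3}db$. In all other factors, we let $\varepsilon$ tend to $0$. This merges the three points into one point of charge $\gamma^{(0)}=(-1,1,0)$ at the origin. Put
\[
\gamma^{(r)}=\gamma^{(0)}+\gamma_1+\dots+\gamma_r.
\]
Since $\alpha_k$ is holomorphic, we may integrate over circles with $|x_1|\ll\dots\ll|x_k|\ll1$. In the variables $t_r=x_r/x_{r+1}$ and $t_k=x_k$, the product of $x_1\cdots x_k$ with the limiting coefficient is a monomial times an invertible power series. The exponent of $t_r$ in this monomial is
\[
r+\frac13\sum_{s\leq r}\gamma^{(s-1)}\cdot\gamma_s=\frac{|\gamma^{(r)}|^2-2}6.
\]
The coordinates of $\gamma^{(r)}$ are distinct modulo $3$, so this exponent is non-negative. Hence the integral of the term is non-zero if and only if every $\gamma^{(r)}$ is a permutation of $(-1,1,0)$. This forces $c_r$ to be the position of $+1$ in $\gamma^{(r-1)}$. So there is exactly one such sequence, and its vectors $\gamma^{(r)}$ run periodically through
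\[
(-1,1,0),\quad(0,-1,1),\quad(1,0,-1).
\]
By the table, it has total charge $(1,1,1)$, so it does occur. Thus exactly one term contributes to $g$. \qed

\section{The Picard modular threefold}\label{s:picard}

Let $\Lambda=H_1(C,\Z)$ for a curve near the above degeneration, and let $V=\Lambda\otimes\Q\cong K^4$. The intersection form can be written as $\langle v,w\rangle=\operatorname{Tr}_{K/\Q}h(v,w)$ with $h$ skew-hermitian and linear in $v$. Let $G$ be the unitary group of $h$. We regard $V_\R$ as a complex vector space via $K\subset\C$.

The $\zeta$-eigenspace of $H^0(C,\Omega^1)$ is spanned by $x^i\,dx/y^2$ for $i=0,1,2$. These three forms are $\C$-linear functionals on $V_\R$. Their common kernel is a line, which varies holomorphically in the ball $\BB\subset\PP(V_\R)$ attached to the signature $(3,1)$. This is one of the period maps of \cite{DM}.

For $3\mid N$, let $S(N)$ be the moduli scheme over $F$ of principally polarized abelian fourfolds with $\OO$-action of this signature and with level $N$ structure modelled on $\Lambda$ (cf.~\cite[\S5]{Ko}). We require the level structure to be symplectic with respect to $e^{2\pi i/N}$. This is a smooth threefold with universal family $\cA$. It may be disconnected. The lattice $\Lambda$ singles out a principal component, which is uniformized by $\BB$. The group $G(\A_f)$ acts on the tower of the $S(N)$, and by quasi-isogenies on $\cA$. This action is defined over $F$.

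The essential point is that the cube roots in (\ref{eq:roots}) exist on a \emph{congruence} cover. This follows from the usual descent argument for cyclic covers (cf.~\cite{Sf}).

\begin{Lemma}\label{Lem:cube}
Let $L\supset K$ be a field, let $a_1,\dots,a_5\in L$ be distinct and $c\in L^\times$. Assume that the $3$-torsion of the Jacobian $J$ of $y^3=c\prod(x-a_i)$ is rational over $L$. Then $(a_j-a_i)/c$ is a cube in $L$ for all $i\neq j$.
\end{Lemma}

\emph{Proof:} Let $P_i$ be the point above $a_i$. The class of $P_i-P_6$ is killed by $1-\zeta$. So it equals $(1-\zeta)Z$ for some $Z\in J[3]$. Represent $Z$ by an $L$-rational divisor away from the ramification points. Choose a function $g$ over $L$ with divisor $P_i-P_6-(1-\zeta)Z$. Its norm to $L(x)$ is $\kappa\,(x-a_i)$ with $\kappa\in L^\times$. Evaluation at $P_j$ shows that $\kappa\,(a_j-a_i)$ is a cube. At $P_6$, the uniformizer $y/x^2$ has norm $c/x+\cdots$. Comparing leading terms, we see that $\kappa c$ is a cube. \qed

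Let $L_0=F(a_1,a_2,a_4)$, and let $L=L_0(J[3])$ for the Jacobian of (\ref{eq:C}). By Lemma \ref{Lem:cube}, we can take for $B$ the normalization of $\mathcal M_{0,6}$ in $L$. The identification $\Lambda=H_1(C,\Z)$ at one point of $B$ determines a level structure over $B$.

\begin{Lemma}\label{Lem:birat}
The map $B\to S(3)$ is birational onto a component over $F$.
\end{Lemma}

\emph{Proof:} Both have dimension three, so it suffices to show injectivity on complex points. Suppose that two points have the same image. By the Torelli theorem, the isomorphism of the Jacobians comes, up to sign, from an isomorphism of the curves commuting with $\zeta$. The group $J[1-\zeta]\cong(\Z/3)^4$ is generated by the $P_i-P_6$, subject only to the relation that their sum is zero. These classes are constant with respect to the level structure. Since $S_6\times\{\pm1\}$ acts faithfully on this group, the sign is $+1$ and each branch point is preserved. So both points lie over the same point of $\mathcal M_{0,6}$, and their level structures differ by a power of $\zeta$.

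It remains to exclude that some $\sigma\in\Gal(L/L_0)$ acts on $J[3]$ as $\zeta$. In that case, $L=L^\sigma(c^{1/3})$ for some $c\in L^\sigma$. After possibly replacing $c$ by $c^2$, the twist $y^3=c\prod(x-a_i)$ has rational $3$-torsion over $L^\sigma$. Since $a_5-a_3=1$, Lemma \ref{Lem:cube} makes $c$ a cube in $L^\sigma$. This is a contradiction. \qed

Let $\cH^k$ be the union, over all levels, of the spaces of invariant forms $\beta\in A^{k+1}(\cA^k)$ with the following property: on any one factor, multiplication by $a\in\Z$ or by $a=\zeta$ multiplies $\beta$ by $a$. This is a smooth representation of $G(\A_f)$. Its elements vanish on the fibres, since there multiplication by $a\in\Z$ acts on $(k+1)$-forms by $a^{k+1}$.

On the principal component, $\beta$ therefore has periods $\beta(v_1,\dots,v_k)$ for $v_r\in V_\R$. They are closed holomorphic $1$-forms on $\BB$, and they are $\C$-linear in each $v_r$. At a point $\mathfrak l\in\BB$, the contraction of $\beta$ with a tangent vector lies in the $k$-th tensor power of the $\zeta$-eigenspace of the holomorphic $1$-forms on the fibre. Hence
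\begin{equation}\label{eq:kill}
\beta(v_1,\dots,v_k)\text{ vanishes at the point }\mathfrak l\text{ if some }v_r\in\mathfrak l.
\end{equation}
We abbreviate $\beta_\delta=\beta(\delta,\dots,\delta)$.

\begin{Proposition}\label{Prop:descent}
There is an element $\beta_k\in\cH^k$ of level $3$ with $\beta_{k,\delta}=\alpha_{k,\delta}$.
\end{Proposition}

\emph{Proof:} Sum the pull-backs of $\alpha_k$ under the $4^k$ projections $(\cC^4)^k\to\cC^k$. The result is invariant under $(S_4)^k$. So it descends along the Abel--Jacobi map to the $k$-th power of the relative Jacobian. This form vanishes on the fibres, and it has the same periods over products of $1$-cycles as $\alpha_k$. By Lemmas \ref{Lem:alpha} and \ref{Lem:birat}, it defines an invariant element of $A^{k+1}(\cA^k)$ over one component of $S(3)$. We extend it by zero.

The integers act semisimply on the cohomology of an abelian scheme. Hence a polynomial in the multiplication maps projects our form to $\cH^k$. This does not change the periods in question. \qed

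\section{Theta functions}\label{s:theta}

We shall expand the periods at the cusp given by $\varepsilon\to0$. There the curve degenerates into two elliptic curves meeting in three nodes, each with local equation $x\cdot(\varepsilon/x)=\varepsilon$. The vanishing cycles are $\delta$, $\zeta\delta$ and $\zeta^2\delta$. So $\OO\delta$ is a primitive isotropic line in $\Lambda$, and the monodromy is
\[
T(v)=v\pm\sum_{i=0}^2\langle v,\zeta^i\delta\rangle\,\zeta^i\delta=v\pm3\,h(v,\delta)\,\delta.
\]
The form $h$ is perfect on $\Lambda[\frac13]$, and every purely imaginary element of $\OO[\frac13]$ has the shape $a-\bar a$. Hence there is an isotropic vector $\delta'\in\Lambda[\frac13]$ with $T\delta'=\delta'+\delta$. We write
\[
V=V_1\oplus V_0,\qquad V_1=K\delta\oplus K\delta',\qquad V_0=V_1^\perp=Kw_1\oplus Kw_2.
\]
The plane $V_0$ is definite, and $\Lambda[\frac13]$ splits accordingly. The points of $\BB$ are the lines
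\[
\C\,(\delta'+\tau\delta+u_1w_1+u_2w_2)\qquad\text{with}\quad\operatorname{Im}\tau>\|u\|^2,
\]
for a suitable hermitian norm. Here we replace $T$ by its inverse if necessary. By the nilpotent orbit theorem \cite{Sm}, the functions $u$ and $\tau-\frac1{2\pi i}\log\varepsilon$ are holomorphic at $\varepsilon=0$.

Let $\cN\subset G$ be the unipotent radical of the stabilizer of $K\delta$. This is a Heisenberg group, an extension of $V_0$ by the translations in $\tau$. For $\beta\in\cH^k$, the period $\beta_\delta$ is invariant under a lattice in $\cN(\Q)$. Thus it has an expansion
\begin{equation}\label{eq:FJ}
\beta_\delta=\sum_{m\in\Q}\Big(\theta_m(u)\,d\tau+\sum_{r=1}^2\theta_{m,r}(u)\,du_r\Big)e^{2\pi im\tau},\qquad\frac{\partial\theta_m}{\partial u_r}=2\pi im\,\theta_{m,r}.
\end{equation}
The function $|\theta_m(u)|\,e^{-2\pi m\|u\|^2}$ is periodic, so $\theta_m=0$ for $m<0$.

Let $\Theta$ be the space of entire functions $\theta$ on $\C^2$ such that $\theta(u)e^{2\pi i\tau/3}$ is invariant under some lattice in $\cN(\Q)$. By the classical theory of theta functions \cite{Mu}, $\Theta$ is the irreducible admissible representation of $\cN(\A_f)$ with the corresponding central character. We obtain an $\cN(\A_f)$-equivariant map
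\[
\FJ:\cH^k\to\Theta,\qquad\beta\mapsto\theta_{1/3}.
\]

\begin{Lemma}\label{Lem:FJ}
$\FJ(\beta_k)\neq0$.
\end{Lemma}

\emph{Proof:} By Proposition \ref{Prop:period}, only $m\in\frac13+\Z$ occurs in (\ref{eq:FJ}). If $\theta_{1/3}$ vanished, the coefficient of $db$ would be $O(\varepsilon^{4/3})$, contrary to the same proposition. \qed

We embed $U$ into $G(\A_f)$ by letting it act trivially on $V_1$ and by scalars on $V_0$. Write $U=U_3\times U'$ for the components at $3$ and away from $3$. The group $U$ normalizes $\cN(\A_f)$. It acts compatibly on $\Theta$ through the Weil representation $\varpi$ of the dual pair $\mathrm U(1)\times\mathrm U(V_0)$. Since $\dim V_0$ is even, we can take the splitting over $\mathrm U(1)$ given by the trivial character. Decomposing Fourier--Jacobi coefficients under this action is an idea of Shintani (cf.~\cite{GR}).

The rational elements $\xi\in\mu_6\subset U$ also act on $\Theta$ by rotation. By Schur's lemma, there is a character $\chi_0$ of $\mu_6$ with
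\begin{equation}\label{eq:rot}
\theta(\xi^{-1}u)=\chi_0(\xi)\,(\varpi(\xi)\theta)(u).
\end{equation}
For a character $\nu$ of $U$, let $\Theta[\nu]$ be the eigenspace under $\varpi$. Put $\ev_0(\theta)=\theta(0)$ and $\ev_1(\theta)=d\theta(0)$.

\begin{Lemma}\label{Lem:nonvan}
Let $j\in\{0,1\}$. Let $\nu$ be a character of $U$ which is non-trivial on $U_3$ and satisfies $(\chi_0\nu)(\xi)=\xi^{-j}$ on $\mu_6$. Then $\ev_j$ does not vanish on $\Theta[\nu]$.
\end{Lemma}

\emph{Proof:} The adelic Weil representation is the tensor product of $\Theta$ with the Fock space at infinity. The group $\mathrm U(1)(\R)$ acts on the polynomials of degree $j$ by a character $\nu_\infty$, and they form the full eigenspace. Restricted to these polynomials, the theta distribution is $\ev_j$.

This distribution is invariant under $\mu_6$, and $\ev_j$ is non-zero on $\Theta$. So by (\ref{eq:rot}), our condition on $\mu_6$ says that $\nu_\infty\nu$ is trivial on $\mu_6$. Since $K$ has class number one,
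\[
\mathrm U(1)(\Q)\backslash\mathrm U(1)(\A)=(\mathrm U(1)(\R)\times U)/\mu_6.
\]
Thus $\nu_\infty\nu$ is an automorphic character. The claim is that its theta lift to the anisotropic group $\mathrm U(V_0)$ is non-zero.

We use the criterion of \cite[Thm.~1.3]{GQT}, for hermitian spaces whose dimensions differ by one: the lift is non-zero if all local lifts are non-zero and the standard $L$-function is holomorphic and non-zero at $s=1$. Here the $L$-function is that of a non-trivial unitary Hecke character of $K$, so the last condition holds.

At infinity, the local lift is non-zero by construction. At $p\neq3$, the plane $V_0$ contains a self-dual lattice. So it is isotropic, and we are in the stable range. At $3$, the first occurrences of a character of $\mathrm U(1)$ in the two Witt towers of even dimension add up to $4$ \cite{SZ}. Only the trivial character occurs in dimension $0$. Hence every other character occurs in dimension $2$ in both towers. \qed

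The exception at $3$ is the reason for using two consecutive weights in the next statement.

\begin{Proposition}\label{Prop:char}
Let $k\geq0$ and let $\chi$ be a character of $U(3)$. Then there are $j\in\{0,1\}$ and $\beta\in\cH^{k+j}$ such that $U(3)$ acts on $\beta$ by $\chi$ and $\ev_j(\FJ(\beta))\neq0$.
\end{Proposition}

\emph{Proof:} Let $\pi_j$ be the span of the translates of $\beta_{k+j}$ under $\cN(\A_f)\rtimes U$. It is finitely generated over $\cN(\A_f)$. So the $\cN(\A_f)$-maps $\pi_j\to\Theta$ form a smooth representation of $U$ of finite dimension. Accordingly, we decompose the restriction of $\FJ$ to $\pi_j$ into non-zero maps $\FJ_\kappa$, indexed by distinct characters $\kappa$ of $U$, with
\[
\FJ_\kappa(z\beta)=\kappa(z)\,\varpi(z)\FJ_\kappa(\beta),\qquad z\in U.
\]
By Lemma \ref{Lem:FJ}, at least one character $\kappa_j$ occurs. The $\FJ_\kappa$ are linearly independent and $\Theta$ is irreducible. Hence
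\begin{equation}\label{eq:onto}
(\FJ_\kappa)_\kappa:\pi_j\to\bigoplus_\kappa\Theta\quad\text{is surjective.}
\end{equation}

We claim that $\kappa_0$ and $\kappa_1$ agree on $\mu_6$ and on $U'$. The map $\FJ$ is equivariant for the rotations by $\mu_6$, so $\kappa_j=\chi_0$ on $\mu_6$ by (\ref{eq:rot}). Let $\cN'$ be the product over $p\neq3$ of the stabilizers of $\Lambda\otimes\Z_p$ in $\cN(\Q_p)$. For $p\neq3$, the central character of $\Theta$ has conductor $\Z_p$, because its index is $\frac13$. Moreover, $\cN'$ maps onto a self-dual lattice in $V_0\otimes\Q_p$. So the $\cN'$-invariants in $\Theta$ are irreducible under $\cN(\Q_3)$, and $U'$ acts on them by a character $\nu'$ which does not depend on $j$. The $U$-translates of $\beta_{k+j}$ generate $\pi_j$ over $\cN(\A_f)$. They are fixed by $\cN'$ and $U'$, since $\beta_{k+j}$ has level $3$. Thus $\kappa_j=\nu'^{-1}$ on $U'$, and the claim follows.

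Extend $\chi$ to a character $\chi^{(j)}$ of $U=\mu_6\times U(3)$ by $\chi^{(j)}(\xi)=\xi^{-j}$. Put $\nu_j=\chi^{(j)}\kappa_j^{-1}$. Then $\nu_0$ and $\nu_1$ agree on $U'\subset U(3)$, but they differ on $\mu_6$. Hence they differ on $U_3$, and one of them, say $\nu_j$, is non-trivial there. By Lemma \ref{Lem:nonvan}, there is $\theta\in\Theta[\nu_j]$ with $\ev_j(\theta)\neq0$.

Place $\theta$ in the summand of $\kappa_j$ in (\ref{eq:onto}), and zero in the others. This vector has character $\kappa_j\nu_j=\chi^{(j)}$. So it lifts to an eigenvector $\beta\in\pi_j$ with the same character, and $\FJ(\beta)=\theta$. \qed

\section{Twisting}\label{s:twist}

We now return to the modular curve. The group $U$ will reappear as a Galois group. This turns the characters of Proposition \ref{Prop:char} into twists of the Hecke character.

\begin{Proposition}\label{Prop:twist}
Let $k\geq0$ and let $\chi$ be a character of $U(3)$. Then, for some $N$, there is a non-zero $\phi\in A^{k+1}(W_k(N))$ with
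\[
\sigma*\phi=\chi(\rho(\sigma))\,\phi\qquad\text{for all }\sigma\in G_F.
\]
\end{Proposition}

\emph{Proof:} Identify $V_0$ with $H_1(E^2,\Q)$ by means of $w_1,w_2$. The abelian fourfold at the point $(\tau,0)\in\BB$ is isogenous to $(E_\tau\otimes\OO)\times E^2$. Here $E_\tau=\C/(\Z+\Z\tau)$ has rational homology $\Q\delta\oplus\Q\delta'$. A level structure on $E_\tau$ and the given adelic level structure on $E^2$ define a level structure on the product. We obtain a map $\iota$ from the tower of the $Y(N)$ to the tower of the $S(N)$. Up to isogeny, it is covered by homomorphisms $\cE\to\cA$ and $E^2\to\cA$.

All these data are defined over $F$, except for the level structure on $E^2$, which $\sigma\in G_F$ multiplies by $\rho(\sigma)$. So $\sigma\iota$ is the composition of $\iota$ with the action of $\rho(\sigma)\in U\subset G(\A_f)$. For an invariant form $\beta$, this gives
\begin{equation}\label{eq:rec}
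\sigma*(\iota^*\beta)=\iota^*(\rho(\sigma)\beta).
\end{equation}
Take $j$ and $\beta$ from Proposition \ref{Prop:char}.

If $j=0$, let $\phi$ be the pull-back of $\beta$ under $\cE^k\to\cA^k$. It has the required character by (\ref{eq:rec}). By (\ref{eq:FJ}), its period over $\delta\times\dots\times\delta$ is $\sum_m\theta_m(0)e^{2\pi im\tau}d\tau$. This is non-zero, since $\theta_{1/3}(0)\neq0$.

If $j=1$, choose $r$ such that $\partial\theta_{1/3}/\partial u_r$ does not vanish at $0$. Pull $\beta$ back under $\cE^k\times E\to\cA^{k+1}$, where $E$ is the $r$-th factor of $E^2$. The result is a holomorphic form of top degree on $W_k(N)\times E$. So it equals $\phi\boxtimes\omega$ for some $\phi$. We recover $\phi$ by multiplying with $\bar\omega$ and integrating over $E$. Hence $\phi\in A^{k+1}(W_k(N))$ by Lemma \ref{Lem:A}, and (\ref{eq:rec}) again gives the character.

To see that $\phi\neq0$, we use (\ref{eq:kill}). It yields the identity
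\[
\beta(\delta,\dots,\delta,\delta')+\tau\,\beta_\delta+\sum_{s=1}^2u_s\,\beta(\delta,\dots,\delta,w_s)=0
\]
on $\BB$. All periods are closed. So we can differentiate and compare the coefficients of $d\tau\wedge du_r$ to find
\[
\beta(\delta,\dots,\delta,w_r)(\partial_\tau)=\beta_\delta(\partial_{u_r})=\sum_m\theta_{m,r}(u)\,e^{2\pi im\tau}.
\]
At $u=0$, the left-hand side is a period of $\phi\boxtimes\omega$. The right-hand side is non-zero there by (\ref{eq:FJ}) and the choice of $r$. \qed

\emph{Proof of Theorem \ref{Thm}:} We work with the modular curves of full level over $\Q$. Over $F$, they are disjoint unions of copies of $Y(N)$. By \cite{De}, the limit of their parabolic cohomology in weight $k+2$ is
\[
\bigoplus_g\pi_g\otimes V_g,
\]
where $g$ runs through the newforms and the $\pi_g$ are distinct irreducible representations of $\mathrm{GL}_2(\A_f)$. The holomorphic forms contain each $\pi_g$ once. The limit of the spaces $A^{k+1}$ is a subrepresentation, so it is the sum of the $\pi_g$ for $g$ in some set $\Sigma$. It is also stable under multiplication by locally constant functions. Hence $\Sigma$ is stable under twisting by Dirichlet characters.

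Let $f$ be a newform of weight $k+2$ with CM by $K$. Its Hecke character differs from the $(k+1)$-st power of that of $E$ by a character of finite order. Therefore the restriction of $V_f$ to $G_F$ contains
\[
\lambda=\psi^{k+1}\cdot(\chi\circ\rho)
\]
for some character $\chi$ of $U(3)$. Take $\phi$ as in Proposition \ref{Prop:twist}. A non-zero component of $\phi$ gives a newform $g\in\Sigma$ such that the restriction of $V_g$ to $G_F$ also contains $\lambda$.

The character $\lambda$ is fixed by $\Gal(\overline\Q/K)$, and complex conjugation takes it to $\lambda^{-1}\neq\lambda$. Hence both $V_f$ and $V_g$ are induced from characters of $\Gal(\overline\Q/K)$ which extend $\lambda$. Their quotient is a character of $\Gal(F/K)$, so it extends to a character $\eta$ of $\Gal(F/\Q)$. Thus $V_f\cong V_g\otimes\eta$. Comparing determinants, we see that $\eta$ has finite order. So $f$ is a Dirichlet twist of $g$, and $f\in\Sigma$.

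Consequently, every cusp form for $\Gamma(N)$ with CM by $K$ lies in $A^{k+1}(W_k(N'))$ for some multiple $N'$ of $N$. Taking the trace to level $N$ completes the proof. \qed

\end{document}
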